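\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Deg}{\mathrm{Deg}}
\newcommand{\Agg}{\mathrm{Agg}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}

\title{Distributed Sparsest Cut and Maximum Flow\\ via Random Circulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
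\maketitle

\begin{abstract}
We show that an $O(\log n)$-approximate sparsest cut of a weighted, undirected graph can be found in $\tO(D+\sqrt n)$ CONGEST rounds, whatever its conductance. We also compute a $(1+\eps)$-approximate maximum flow in $\tO((D+\sqrt n)/\eps^2)$ rounds. For constant $\eps$, both results match known lower bounds up to polylogarithmic factors. The second removes the $n^{o(1)}$ factor from the algorithm of [Ghaffari, Karrenbauer, Kuhn, Lenzen, Patt-Shamir; PODC~15]. We obtain similar bounds for $k$-way conductance, for every $k$, and for expander decomposition.

All our algorithms consist of polylogarithmically many aggregations over disjoint connected subgraphs. Hence they take $\tO(D)$ rounds on minor-free networks, and they route general demands in universally optimal time when the topology is known.

The results follow from a congestion approximator of polylogarithmic quality that is built from such aggregations. Its construction never traces the paths of a general flow. Instead, we add random circulations to the flow until it is supported on a forest.
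\end{abstract}

\section{Introduction}
The cuts of a network determine how much traffic it can carry. The maximum flow problem asks for the bottleneck of one given demand, and the sparsest cut problem asks for the worst bottleneck relative to the size of the parts it separates. Sparse cuts are also the building block of expander decompositions, on which many distributed algorithms rely.

We study these problems in the CONGEST model. The network is a connected, undirected graph $G=(V,E)$ with $n$ vertices, hop diameter $D$, and integer weights $1\le w(e)\le n^{O(1)}$. In every synchronous round, $O(\log n)$ bits can cross each edge. We write $\delta(S)$ for the weight of the edges leaving $S$, and $\Vol(S)$ for the sum of the weighted degrees in $S$. The \emph{conductance} of a cut and of the graph are
\[
\phi(S):=\frac{\delta(S)}{\min\{\Vol(S),\Vol(V\setminus S)\}},\qquad \phi(G):=\min_{\emptyset\ne S\subsetneq V}\phi(S).
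\]

Minimum spanning trees, minimum cuts and approximate shortest paths reduce to $\tO(1)$ \emph{aggregation rounds}, in which disjoint connected subgraphs each compute a sum or a minimum \cite{GH16,GZ22,RGH22}.\footnote{$\tO$ hides $\poly\log n$ factors. To output a shortest path tree, \cite{RGH22} also uses an oracle for Eulerian orientations.} Let $\Agg(G)$ be the number of CONGEST rounds needed to simulate one aggregation round. It is known \cite{ZGY22,GZ22} that
\begin{itemize}
\item $\Agg(G)=\tO(D+\sqrt n)$ on every graph;
\item $\Agg(G)=\tO(D)$ if $G$ excludes a fixed minor;
\item $\Agg(G)=\tO(\SQ(G))$ if the topology is known, and $\Agg(G)\le\poly(\SQ(G))\,n^{o(1)}$ otherwise.
\end{itemize}
Here $\SQ(G)$ is the \emph{shortcut quality}, which is a lower bound for these problems on the specific network $G$, up to polylogarithmic factors \cite{HWZ21}. An algorithm that meets this bound is called \emph{universally optimal}. To our knowledge, no such reduction was known for maximum flow or for sparsest cut. We give one for both.

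\subsection{Our Contribution on Sparsest Cut Approximation}

\begin{theorem}\label{thm:cut}
There is a randomized CONGEST algorithm that w.h.p.\ finds a cut $S$ with $\phi(S)\le O(\log n)\cdot\phi(G)$ in $\tO(\Agg(G))\le\tO(D+\sqrt n)$ rounds.
\end{theorem}

The running times of earlier algorithms grow with $1/\phi$, where $\phi=\phi(G)$. Improving on \cite{DMP15,KM15}, Maus \textcircled{r} de Vos \cite{MdV25} compute a value between $\phi$ and $O(\sqrt\phi)$ in $O(\log^2n/\phi)$ rounds. Chen, Meierhans, Probst Gutenberg, and Saranurak \cite{CMPS25} obtain the ratio $O(\log^2n)$ on unweighted graphs in $\tO(1/\phi^4)$ rounds. These algorithms can be faster than ours when $\phi$ is large. For small $\phi$, \cite{MdV25} describes two options. One is to collect a sparsifier in $\tO(n)$ rounds. The other is to use a Laplacian solver \cite{FGL21} in $(D+\sqrt n)n^{o(1)}$ rounds, which leaves a ratio of $O(1/\sqrt\phi)$.

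\paragraph{$k$-Way Sparsest Cut.}
The $k$-way conductance $\phi_k$ is the minimum of $\max_i\delta(V_i)/\Vol(V_i)$ over disjoint non-empty sets $V_1,\dots,V_k$. For constant $k$, \cite{MdV25} computes a value between $\phi_k$ and $O(\sqrt{\phi_k})$ in $\tO(\poly(1/\phi_k))$ rounds. Our ratio and our running time depend on neither $k$ nor $\phi_k$.

\begin{theorem}\label{thm:kway}
For every $2\le k\le n$, we can find w.h.p.\ in $\tO(\Agg(G))$ rounds disjoint non-empty sets $V_1,\dots,V_k$ with $\delta(V_i)/\Vol(V_i)\le\phi_k\cdot\poly\log n$ for all $i$.
\end{theorem}

\paragraph{Expander Decomposition.}
We also remove the dependence on $\phi$ from the $\tO(1/\phi^4)$-round decomposition of \cite{CMPS25}, and we allow weights.

\begin{theorem}\label{thm:ed}
For every $\phi\in(0,1)$, we can partition $V$ w.h.p.\ in $\tO(\Agg(G))$ rounds such that every part induces a graph of conductance at least $\phi$, and the edges between parts have weight $\tO(\phi)\cdot w(E)$.
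\end{theorem}

\subsection{Our Contributions on Flow Approximation}
A \emph{demand} is a vector $b\in\R^V$ whose entries sum to zero. Let $\opt(b)$ be the least congestion $\max_e|f_e|/w(e)$ of a flow $f$ whose net outflow $\dv f$ equals $b$.

\begin{theorem}[Maximum flow]\label{thm:flow}
Given $0<\eps\le 1$ and a demand $b\ne0$ with $O(\log n)$-bit entries, we can compute w.h.p.\ in $\tO(\Agg(G)/\eps^2)$ rounds a cut $S$ and a flow that routes $b$ with congestion at most $(1+\eps)|b(S)|/\delta(S)\le(1+\eps)\opt(b)$. For $b=\one_s-\one_t$, this yields a $(1+\eps)$-approximate maximum $s$-$t$ flow and minimum $s$-$t$ cut.
\end{theorem}

The best previous bound for general graphs is $(D+\sqrt n)n^{o(1)}\eps^{-3}$, due to Ghaffari, Karrenbauer, Kuhn, Lenzen, and Patt-Shamir \cite{GKK15}. All theorems above rest on the following one, which is our main technical result.

\begin{theorem}[Congestion approximator]\label{thm:main}
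In $\tO(1)$ aggregation rounds we can compute w.h.p.\ $O(\log n)$ nested partitions of $V$ into connected sets, from the singletons to $\{V\}$, such that the family $\C$ of all their sets satisfies
\[
\opt(b)\le\alpha\cdot\max_{C\in\C\setminus\{V\}}\frac{|b(C)|}{\delta(C)}\quad\text{for every demand } b,\qquad\text{where }\alpha=\poly\log n.
\]
\end{theorem}

We have not optimized the polylogarithmic factors, and their exponents are large.

\paragraph{Lower Bound.}
Approximating the sparsest cut or the maximum flow of a weighted graph takes $\tilde\Omega(D+\sqrt n)$ rounds in the worst case \cite{DMP15,DHK12}. Approximating $\opt(b)$ takes $\tilde\Omega(\SQ(G))$ rounds on every topology, see Section~\ref{sec:lb}.

\subsection{Related Work}
\paragraph{Congestion Approximators.}
R\"acke \cite{Rac02} proved that laminar congestion approximators exist, and Sherman \cite{She13} showed how to compute flows with them. Agarwal et al.\ \cite{AKL24} construct them in polylogarithmic parallel depth, using a parallel decomposition of flows into paths. Our outer loop is the bottom-up scheme of Li, Rao, and Wang \cite{LRW25}. As in the work of Fleischmann, Li, and Li \cite{FLL25}, each level may leave a small region unfinished. See \cite{Vau26} for recent sequential bounds.

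\paragraph{Cut-Matching Games and Trimming.}
Averaging along matchings chosen by random projections is the idea of Khandekar, Rao, and Vazirani \cite{KRV09}. For Theorem~\ref{thm:cut} we use the cut player of Orecchia, Schulman, Vazirani, and Vishnoi \cite{OSVV08}. Trimming is due to Saranurak and Wang \cite{SW19}. Our version is a one-sided fair cut in the sense of \cite{LNPS23}, computed by the iteration of Li and Li \cite{LL25}. We include proofs of these known tools because we need them in the aggregation model.

\paragraph{Rounding to Forests.}
Rozho\v n et al.\ \cite{RGH22} round transshipment flows to forests with their Eulerian orientation oracle. De Vos et al.\ \cite{VWB26} round fractional assignments to forests with short cycle covers, which costs a factor $n^{o(1)}$. Jambulapati et al.\ \cite{JSS24} sparsify Eulerian graphs by adding random circulations, which they obtain from a Laplacian solver. We use the same kind of random process, but need neither the oracle, nor cycle covers, nor a solver.

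\paragraph{Planar Networks.}
Flows in planar networks have been studied separately \cite{ADPW25,Sen26}. The references of \cite{Sen26} include recent work on approximate flows in undirected planar graphs, and we claim no novelty for that special case.

\subsection{Technical Overview}
\paragraph{Building From the Bottom Up.}
Connect every vertex $v$ to an extra \emph{ground} vertex by an edge of weight $\mu_v$. If $\mu$ is the degree vector, the singletons are a good congestion approximator for this graph. Using flows in the grounded graph, we compute a partition that extends the approximator to new weights of at most half the total. After $O(\log n)$ levels the ground is gone. The quality of the old approximator affects only the time needed to compute the next partition, so the losses do not multiply.

\paragraph{The Obstacle: Flow Paths.}
The partition is found by a cut-matching game, which repeatedly averages values between the two ends of each path of a flow. These paths can be long, and many of them can share a vertex. An aggregation round, however, serves only vertex-disjoint subgraphs. If the flow lives on a forest, the averaging takes $O(\log n)$ aggregations. So we first round the flow.

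\begin{center}
\fbox{\parbox{0.9\textwidth}{\textbf{Forest Rounding.} While the support of $f$ contains a cycle:
\begin{enumerate}
\item Sample a symmetric random circulation $z$ with $|z_e|\le|f_e|/2$ that is large on many edges.
\item Replace $f$ by $f+z$, and delete the edges with negligible flow.
\end{enumerate}}}
\end{center}
The flow on each edge does not grow in expectation, while its logarithm drifts downwards. This ends the process after $\tO(1)$ steps.

\paragraph{Halving the Scale.}
Both the circulations and the partition come from one simple scheme. We embed the vertices by the rows of a product of averaging matrices, so that every current cluster has diameter at most $\Delta$. The variance inside the clusters is then at most $\Delta^2$ per unit of weight. After $\tO(1)$ averaging steps, the embedding must therefore be so smooth that we can cheaply cut it into clusters of diameter $\Delta/2$. We repeat this $O(\log n)$ times, without recursion or balanced cuts. For circulations, an averaging step is one step of the power method. For the partition, it is an average along a rounded flow.

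\paragraph{Probabilistic Guarantees.}
A rounded flow respects the capacities only in expectation. Hence the partition is good for each \emph{fixed} cut only with constant probability, whereas the next level needs it to be good for all cuts. We take the common refinement of $O(\log n)$ independent runs, and a union bound over the $O(n)$ sets of R\"acke's decomposition. That decomposition appears only in the analysis.

\subsection{Outline}
Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:flow}. Section~\ref{sec:cuts} derives the results on sparse cuts and discusses lower bounds. Appendix~\ref{app} contains the multiplicative weights arguments and treats bit precision.

\section{Approximating Congestion}\label{sec:main}

\subsection{Aggregations, Flows, and Averaging}
From now on, a \emph{round} is an aggregation round, in the Minor-Aggregation model of \cite{ZGY22,GZ22}. Both vertices and edges hold data, and messages have $\tO(1)$ bits. In one round, every edge can read from its endpoints, and every vertex can learn the sum or minimum of values on its incident edges. Moreover, for any chosen $E'\subseteq E$, every component of $(V,E')$ can learn the sum or minimum of values on its vertices.

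We use the following facts from \cite{ZGY22,GZ22}. With overhead $\tO(1)$, an algorithm can be run on a minor, on vertex-disjoint connected subgraphs simultaneously, or with an additional virtual vertex. In $\tO(1)$ rounds one can compute a maximum weight spanning forest, root a forest, and compute all subtree sums and ancestor sums. In particular, one can find centroids and route demands on a forest.

\paragraph{Notation.}
We write $x(S)=\sum_{v\in S}x_v$, $x^\pm=\max\{\pm x,0\}$, and $x\one_S$ for $x$ with the entries outside $S$ set to zero. For $F\subseteq E$, $\deg_F$ is the weighted degree vector of $F$. For vertex weights $\mu\ge0$, whose non-zero entries always lie between $n^{-O(1)}$ and $n^{O(1)}$, let
\[
\TV(x):=\sum_{uv\in E}w(uv)|x_u-x_v|,\qquad \|x\|_\mu:=\sum_v\mu_v|x_v|,\qquad N_\mu(x):=\TV(x)+\|x\|_\mu .
\]
We write $\TV_H$ for the first sum taken over another weighted graph or edge set $H$, and $N_\mu(S):=N_\mu(\one_S)=\delta(S)+\mu(S)$. Since $G$ is connected, $\max x-\min x\le\TV(x)$.

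The graph $G_\mu$ has an additional ground vertex $o$ and edges of weight $w(vo)=\mu_v$. A \emph{flow} is an antisymmetric function on the arcs, and $\dv f\in\R^V$ is its net outflow at the vertices other than $o$. By the max-flow min-cut theorem, the least congestion needed to route $b\in\R^V$ in $G_\mu$ is $\opt_\mu(b)=\max_{S\subseteq V}|b(S)|/N_\mu(S)$. If $\mu=0$, we require $b(V)=0$. Terms $0/0$ are omitted.

\begin{definition}\label{def:apx}
Let $\C$ be a union of $O(\log n)$ \emph{layers}, each consisting of disjoint connected subsets of $V$. We call $\C$ an \emph{$\alpha$-approximator for $\mu$} if every $x\in\R^V$ can be written as
\[
x=\sum_{C\in\C}a_C\one_C\qquad\text{with}\qquad\sum_{C\in\C}|a_C|N_\mu(C)\le\alpha N_\mu(x).
\]
\end{definition}
Taking $x=\one_S$ shows that $\opt_\mu(b)\le\alpha\max_{C\in\C}|b(C)|/N_\mu(C)$. By linear programming duality, this inequality for all $b$ conversely implies that the representations exist. So R\"acke's theorem has the following consequence.

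\begin{theorem}[\cite{Rac02}]\label{thm:racke}
There is a laminar family $\mathcal R$, hence with at most $2n$ sets, such that every $x\in\R^V$ equals $\sum_{C\in\mathcal R}a_C\one_C$ with $\sum_C|a_C|\delta(C)\le O(\log^3n)\TV(x)$.
\end{theorem}

\paragraph{Averaging.}
Let $H$ be a weighted graph on $V$ with Laplacian $L_H$ and $\deg_H\le\mu$. Its \emph{averaging matrix} is $W=I-\frac12\diag(\mu)^{-1}L_H$, where rows with $\mu_v=0$ are those of $I$. It is stochastic, and
\begin{align}
\textstyle\sum_v\mu_vx_v^2-\sum_v\mu_v(Wx)_v^2&\ge\tfrac12x^TL_Hx,\label{eq:drop}\\
(W^tx)^TL_H(W^tx)&\le\textstyle\frac1t\sum_v\mu_vx_v^2,\label{eq:heat}\\
\|Wx\|_\mu\le\|x\|_\mu,\qquad\|x-Wx\|_\mu&\le\TV_H(x).\label{eq:l1}
\end{align}
Indeed, $W$ is self-adjoint for the $\mu$-weighted inner product, with eigenvalues $1-\lambda\in[0,1]$. In an eigenbasis, \eqref{eq:drop} and \eqref{eq:heat} say that $1-(1-\lambda)^2\ge\lambda$ and $2\lambda(1-\lambda)^{2t}\le1/t$. The triangle inequality gives \eqref{eq:l1}.

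\subsection{Routing With an Approximator}
The next two lemmas adapt \cite{She13} and \cite{LNPS23}. They are proved in Appendix~\ref{app:mwu}. Both assume an $\alpha$-approximator for $\mu$ and $0<\eps\le1$, and both take $\tO(\alpha^2/\eps^2)$ rounds.

\begin{lemma}[Routing]\label{lm:route}
Given $b\ne0$, we can compute a set $S$ and a flow in $G_\mu$ that routes $b$ with congestion at most $(1+\eps)|b(S)|/N_\mu(S)$.
\end{lemma}

For capacities $c$ on the arcs of $G_\mu$, let $c(X)$ be the total capacity of the arcs leaving $X\subseteq V$, including those to $o$.

\begin{lemma}[Route or cut]\label{lm:roc}
Let $\mu\ne0$. Given supplies $s\ge0$ and arc capacities $0\le c\le3w$, we can compute a set $X\subseteq V$, a vector $\bar s$, and flows $g,g'$ in $G_\mu$ such that
\[
c(X)\le s(X),\qquad s\one_{V\setminus X}\le\bar s\le s,\qquad\dv(g+g')=\bar s,\qquad g\le c,\qquad|g'|\le\eps w .
\]
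\end{lemma}

\subsection{Warm-up: Large Circulations}
We first show how to cut an embedding at a given scale. Fix a sufficiently large $\Lambda=\Theta(\log n)$, and let $\kappa:=16\Lambda^{3/2}$.

\begin{lemma}[Labels]\label{lm:labels}
Let $Y$ be a stochastic matrix with rows $y_v$ that can be applied to a vector in $\tO(1)$ rounds. Let $\mu\ge0$, $\ell\ge n^{-O(1)}$, and $1/\poly\log n\le\xi<1$. In $\tO(1)$ rounds we can compute a set $B$ with $\mu(B)\le\xi\mu(V)$ and labels of $q=O(\log^2n)$ bits on $V\setminus B$ such that w.h.p., for all $u,v\notin B$,
\[
\|y_u-y_v\|_2\le\ell\ \text{ if their labels agree},\qquad\|y_u-y_v\|_2\ge\xi\ell/\kappa\ \text{ otherwise}.
\]
\end{lemma}
\begin{proof}
Compute $p^j=Y\sigma^j$ for $\Lambda$ independent uniform sign vectors $\sigma^j$. For a unit vector $y$, we have $|\langle y,\sigma^j\rangle|\ge\frac12$ with probability at least $\frac3{16}$ by the Paley--Zygmund Inequality (see \cite[Appendix A]{MdV25}). By Hoeffding's Inequality, $|\langle y,\sigma^j\rangle|>\sqrt\Lambda$ with probability at most $2e^{-\Lambda/2}$. So w.h.p.\ all pairs satisfy
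\[
\tfrac12\|y_u-y_v\|_2\le\max_j|p^j_u-p^j_v|\le\sqrt\Lambda\,\|y_u-y_v\|_2 .
\]
Let $a=\lceil\Lambda/\xi\rceil$, and divide the real line into consecutively numbered cells of length $\ell/(4a)$. For each $j$, choose the residue class modulo $a$ whose cells contain the least $\mu$-weight of the points $p^j_v$, and put these vertices into $B$. Then $\mu(B)\le\Lambda\mu(V)/a\le\xi\mu(V)$.

The other cells form stripes of length less than $\ell/4$, separated by gaps of length $\ell/(4a)\ge\xi\ell/(8\Lambda)$. The label of $v$ lists, for every $j$, the index of the stripe containing $p^j_v$. As $|p^j_v|\le1$, an index has $O(\log n)$ bits. Both claimed inequalities follow, with a factor $2$ to spare.
\end{proof}

A \emph{circulation} is a flow $z$ with $\dv z=0$.

\begin{lemma}[Large circulations]\label{lm:circ}
Let $T\subseteq E$ be a forest, and let $R\subseteq E\setminus T$ be a non-empty set of edges, each of which closes a cycle with $T$. In $\tO(1)$ rounds we can sample a circulation $z$ on $T\cup R$ such that $\|z\|_\infty\le1$, the vectors $z$ and $-z$ have the same distribution, and $\E\sum_{e\in R}z_e^2\ge|R|/\poly\log n$.
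\end{lemma}
\begin{proof}
We ignore the weights in this proof. A circulation on $T\cup R$ is determined by its values on $R$, which are arbitrary, and it can be computed from them by subtree sums.

\textbf{Shrinking the forest.} Root $T$ and mark the endpoints of $R$. Delete every vertex whose subtree has no marked vertex. Then contract the parent edge of every unmarked vertex that has exactly one remaining child. Every circulation vanishes on the deleted edges, and on a contracted edge it equals its value on the next uncontracted edge below. So we may work in the resulting minor. The lower endpoint of each of its tree edges is marked or has at least two children. Hence the minor has $m\le5|R|$ edges. Let $d$ be its degree vector.

\textbf{Mixing.} Let $\Delta_i=2^{1-i}$, choose $J=O(\log n)$ with $\sqrt n\,m\Delta_J\le1$, and set $\xi=1/(300J)$ and $t=\lceil8\kappa^2/\xi^4\rceil$. We construct edge sets $E_0\supseteq\dots\supseteq E_J$ and stochastic matrices $Y_0,\dots,Y_J$ such that the rows $y_v$ of $Y_i$ satisfy
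\begin{equation}\label{eq:energy}
\sum_{uv\in E_i}\|y_u-y_v\|_2^2\le m\Delta_i^2 .
\end{equation}
Initially, $E_0$ contains all edges and $Y_0=I$.

Given $Y_i$, apply Lemma~\ref{lm:labels} with weights $d$ and $\ell=\kappa\Delta_i/\xi^2$. Obtain $E_{i+1}$ by deleting the edges that touch $B$ or join different labels. There are at most $2\xi m$ edges of the first kind. Those of the second kind have length at least $\Delta_i/\xi$, so by \eqref{eq:energy} there are at most $\xi^2m$ of them. Thus at most $3\xi Jm=m/100$ edges are deleted overall.

Let $W$ be the averaging matrix of $E_{i+1}$ for the weights $d$, and let $Y_{i+1}=W^tY_i$. To check \eqref{eq:energy}, choose one vertex in each component of $E_{i+1}$, and subtract its row of $Y_i$ from all rows of the component. This does not change the differences along edges of $E_{i+1}$, before or after applying $W^t$. All rows now have norm at most $\ell$. Applying \eqref{eq:heat} to each column bounds the new sum by $2m\ell^2/t\le m\Delta_{i+1}^2$.

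\textbf{Cancelling the divergence.} Let $\sigma$ be a flow on $E_J$. The matrix $Y_J^T$ is a product of $Jt$ transposed averaging matrices. Apply them one by one to $b=\dv\sigma$. Each step has the form $b\mapsto b-\dv h$, where $h(u,v)=\frac12(b_u/d_u-b_v/d_v)$ on the edges of that step. Let $\mathcal P\sigma$ be $\sigma$ minus the sum of these flows $h$. The map $\mathcal P$ is linear, it fixes every circulation on $E_J$, and
\[
\dv\mathcal P\sigma=Y_J^T\dv\sigma=\sum_{uv\in E_J}\sigma(u,v)(y_u-y_v).
\]

Now let $\sigma$ consist of independent uniform signs. Then $|b_v|\le d_v$ holds initially. Each step preserves this, since it applies a stochastic matrix to the vector $(b_v/d_v)_v$. Hence $\|\mathcal P\sigma\|_\infty\le1+Jt$. By \eqref{eq:energy} and Cauchy--Schwarz, $\|\dv\mathcal P\sigma\|_1\le\sqrt n\,m\Delta_J\le1$. The circulation that agrees with $\mathcal P\sigma$ on $R$ therefore differs from it by at most $1$ on each tree edge. Let $z$ be this circulation divided by $2+Jt$. If $\|z\|_\infty>1$, which requires a failure of Lemma~\ref{lm:labels}, we output $0$. The distribution of $z$ is symmetric.

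\textbf{Size.} For the analysis only, delete at most $m/100$ further edges from $E_J$ by ball growing, so that every component has radius $O(\log n)$. At most $m/50\le|R|/10$ edges are now missing. Suppose that $a$ of them are tree edges. Then at most $a$ of the surviving edges of $R$ are bridges. Indeed, the deletions increased the number of trees by $a$, adding each such bridge decreases it by one, and $R$ never connects different original trees.

So at least $0.9|R|$ edges $e\in R$ survive and are not bridges. Each lies on a fundamental cycle of a BFS tree of its component, and this cycle has length $O(\log n)$. The unit circulation $\chi$ around it satisfies $|(\mathcal P\chi)_e|=1$. Thus row $e$ of $\mathcal P$ has squared norm at least $1/\|\chi\|_2^2=\Omega(1/\log n)$. This squared norm equals $\E(\mathcal P\sigma)_e^2$.
\end{proof}

\subsection{Rounding a Flow to a Forest}

\begin{theorem}[Forest rounding]\label{thm:forest}
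Let $f$ be a flow on $G$ with $|f|\le n^{O(1)}$, and let $\zeta\ge n^{-O(1)}$. In $\tO(1)$ rounds we can sample a flow $f^*$ supported on a forest such that $\E|f^*_e|\le|f_e|$ for every edge $e$, and w.h.p.\ $\|\dv f^*-\dv f\|_1\le\zeta$.
\end{theorem}
\begin{proof}
Orient the edges so that $f\ge0$, and let $\zeta_0=\zeta/n^2$. To \emph{clean} $f$, we set all values below $\zeta_0$ to zero, and we abort by setting $f=0$ if some value exceeds a sufficiently large polynomial in $n$. We clean $f$ at the start and after every iteration.

In an iteration, compute a maximum weight spanning forest $T$ of the support of $f$, with $f$ as weights. Let $r$ be the number of support edges outside $T$. If $r=0$, stop. Otherwise, choose a power of two $\lambda$ such that $R=\{e\notin T:\lambda\le f_e<2\lambda\}$ has $\Omega(r/\log n)$ edges. Since $T$ has maximum weight, every edge of $R$ closes a cycle with $\{e\in T:f_e\ge\lambda\}$. Apply Lemma~\ref{lm:circ} to this forest and $R$, and replace $f$ by $f+\lambda z/2$. Every value changes by at most half of itself.

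\textbf{Progress.} Consider
\[
\Psi(f):=\min_{T'\text{ forest}}\ \sum_{e\notin T',\,f_e>0}\log_2(4f_e/\zeta_0).
\]
All summands are at least $1$, even before cleaning. So cleaning does not increase $\Psi$, and $\Psi<1$ only if the support is a forest. At the start of an iteration, $T$ attains the minimum and $\Psi=O(r\log n)$.

Put $a_e=\lambda z_e/(2f_e)$. By symmetry, $\E\ln(1+a_e)=\frac12\E\ln(1-a_e^2)\le-\frac12\E a_e^2$. For $e\in R$ we have $|a_e|\ge|z_e|/4$. Evaluating the new potential at the old forest $T$, we see that $\Psi$ decreases in expectation by at least $\frac1{32}\E\sum_{e\in R}z_e^2\ge\Psi/\poly\log n$. After $\tO(1)$ iterations, $\E\Psi$ is an arbitrarily small inverse polynomial, so w.h.p.\ the support is a forest. If it is not, we abort.

\textbf{Guarantees.} Each $f_e$ is a non-negative supermartingale. This gives $\E|f_e^*|\le|f_e|$. By Markov's Inequality and a union bound, it also shows that w.h.p.\ cleaning never aborts. In that case the divergence changes only when a value below $\zeta_0$ is set to zero, which happens at most once per edge.
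\end{proof}

On a forest, we can communicate along all flow paths at once.

\begin{lemma}[Transport]\label{lm:transport}
Let $f^*$ be a flow supported on a forest, and let $d=\dv f^*$. There is a non-negative matrix $\Pi$ with row sums $d^+$ and column sums $d^-$ such that, for all $x$,
\[
\sum_{u,v}\Pi_{uv}|x_u-x_v|\le\sum_{uv\in E}|f^*_{uv}|\,|x_u-x_v| .
\]
Moreover, $\Pi_{uv}>0$ only if $u$ and $v$ lie in the same tree, and both $\Pi$ and $\Pi^T$ can be applied to a vector in $\tO(1)$ rounds.
\end{lemma}
\begin{proof}
Orient the forest along the flow. Let $t_v$ be $d^+_v$ plus the inflow of $v$, which equals $d^-_v$ plus its outflow. Start mass $d^+_u$ at every $u$. Of the mass that visits $v$, a fraction $f^*(v,v')/t_v$ moves to each out-neighbor $v'$, and the rest stops. By induction in topological order, mass $t_v$ visits $v$, mass $|f^*_e|$ crosses $e$, and mass $d^-_v$ stops at $v$. Let $\Pi_{uv}$ be the mass that starts at $u$ and stops at $v$. The inequality is the triangle inequality along the paths.

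Now take a centroid decomposition of the forest. It has $O(\log n)$ levels of disjoint subtrees. For a subtree $K$ with centroid $\rho$ and $u,v\in K$, let $a^K_u$ be the mass from $u$ that visits $\rho$. Let $b^K_v$ be the fraction of the mass at $\rho$ that stops at $v$. These are products along paths to $\rho$, so we obtain them from ancestor sums of logarithms and of indicators of wrongly oriented edges.

If the $u$-$v$ path contains $\rho$, then $a^K_ub^K_v=\Pi_{uv}$. Otherwise $u$ and $v$ lie in the same branch at $\rho$. The edge joining that branch to $\rho$ has only one direction, so $a^K_ub^K_v=0$. Hence $\Pi=\sum_Ka^K(b^K)^T$, and each level costs one aggregation.
\end{proof}

\subsection{A Weak Expander Decomposition}
For $F\subseteq E$ and $U\subseteq V$, define the seminorm
\[
\psi_{F,U}(x):=\min\big\{\|(x-\bar x)\one_{V\setminus U}\|_\mu:\ \bar x\text{ is constant on each component of }G\setminus F\big\}.
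\]
It can only decrease when $F$ or $U$ grows.

\begin{lemma}\label{lm:weak}
There is a fixed $\gamma_0=\poly\log n$ for which the following holds. Given an $\alpha$-approximator for an integer vector $\mu\ne0$, we can compute w.h.p.\ in $\tO(\alpha^2)$ rounds sets $F$ and $U$ with $w(F)+\mu(U)\le\mu(V)/200$ and $\psi_{F,U}(x)\le\gamma_0\TV(x)$ for all $x\in\R^V$.
\end{lemma}
\begin{proof}
Let $M=\mu(V)$. Choose $J=O(\log n)$ with $2^{1-J}\sqrt n\,M\le1$, and let $\xi=1/(200\Lambda J(2q+1))$. We perform $\Lambda$ independent runs, and output the union of their sets $F$ and the union of their sets $U$.

A run maintains $F$, $U$, and a product $Y$ of averaging matrices, with rows $y_v$. Initially $F=U=\emptyset$ and $Y=I$. \emph{Clusters} are the components of $G\setminus F$. A vertex is \emph{active} if $\mu_v>0$ and $v\notin U$. There are $J$ phases, with scales $\Delta=2,1,\frac12,\dots$. At the start of a phase, any two active vertices of a cluster satisfy $\|y_u-y_v\|_2\le\Delta$. The phase repeats the following step.

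\textbf{One step.} Apply Lemma~\ref{lm:labels} with $\ell=\Delta/2$. For each of the $q$ bit positions, let $P$ and $Q$ be the sets of active vertices outside $B$ whose bit is $1$ and $0$, respectively. Apply Lemma~\ref{lm:roc} with $\eps=\xi^2/18$ and $s=\xi\mu\one_P$. The capacities are $c=w$ on both arcs of every edge of $E\setminus F$, $c(v,o)=\mu_v$ for $v\in Q$, and $0$ elsewhere. The resulting set $X$ satisfies
\begin{equation}\label{eq:cheap}
w\big(E(X,V\setminus X)\setminus F\big)+\mu(Q\cap X)=c(X)\le\xi M .
\end{equation}
We say that the position \emph{passes} if $\mu(P\setminus X)\le\xi M$.

\textbf{Case 1: all positions pass.} Add $B$ to $U$. For every position, add $E(X,V\setminus X)$ to $F$, and add $P\setminus X$ and $Q\cap X$ to $U$. Two active vertices of a new cluster lie on the same side of every $X$, so they have the same label. Thus their distance is at most $\Delta/2$, and the phase ends. By \eqref{eq:cheap}, $w(F)+\mu(U)$ has grown by at most $(2q+1)\xi M$. Over all phases and runs, this sums to at most $M/200$.

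\textbf{Case 2: some position does not pass.} For this position, $\bar s(V)\ge\xi^2M$ and $0\le\bar s\le\mu\one_P$. The vector $t_v=g(v,o)$ satisfies $0\le t\le\mu\one_Q$. Let $f$ be the restriction of $g+g'$ to $E\setminus F$. Then $|f|\le2w$, and $\dv f$ differs from $\bar s-t$ by at most $\eps(2w(F)+M)\le2\eps M$ in $\ell_1$-norm. Apply Theorem~\ref{thm:forest} with $\zeta=\eps$, and then Lemma~\ref{lm:transport}. W.h.p.\ we get $d=\bar s-t+e$ with $\|e\|_1\le3\eps M$.

The entries of $\Pi$ sum to $d^+(V)\ge\bar s(V)-\|e\|_1$. Multiply each non-zero row $u$ by $\min\{1,(\mu\one_P)_u/d^+_u\}$, and each non-zero column $v$ by $\min\{1,(\mu\one_Q)_v/d^-_v\}$. This loses at most $2\|e\|_1$. We view the result as a weighted bipartite graph $H$ between $P$ and $Q$. It satisfies $\deg_H\le\mu$, its edges stay inside clusters, and its total weight is at least $\xi^2M-9\eps M=\xi^2M/2$. Conditioned on everything before the rounding, every fixed $x$ satisfies
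\begin{equation}\label{eq:exp}
\E\,\TV_H(x)\le2\TV(x).
\end{equation}
We replace $Y$ by $WY$, where $W$ is the averaging matrix of $H$.

\textbf{Number of steps.} For each cluster with an active vertex, record the row of one such vertex at the start of the phase. Let $\Phi$ be the sum over all active $v$ of $\mu_v$ times the squared distance from $y_v$ to the recorded row of its cluster. Initially $\Phi\le M\Delta^2$. The endpoints of an edge of $H$ have different labels. Applying \eqref{eq:drop} to each column, Case~2 decreases $\Phi$ by at least
\[
\frac12\cdot\frac{\xi^2M}2\cdot\Big(\frac{\xi\Delta}{2\kappa}\Big)^2 .
\]
So w.h.p.\ Case~2 occurs at most $K:=16J\kappa^2/\xi^4=\tO(1)$ times in a run. We stop any run that would exceed this number. In particular, $Y$ can always be applied in $\tO(1)$ rounds.

\textbf{One vector.} Consider the end of a successful run, with $Y=W_k\cdots W_1$ and graphs $H_1,\dots,H_k$. We have $x-Yx=\sum_iW_k\cdots W_{i+1}(x-W_ix)$, so \eqref{eq:l1} gives $\|x-Yx\|_\mu\le\sum_i\TV_{H_i}(x)$. Let $u,v$ be active vertices of one cluster. The entries of $y_u-y_v$ sum to zero, so
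\[
|(Yx)_u-(Yx)_v|\le2^{1-J}\sqrt n\,(\max x-\min x)\le\TV(x)/M .
\]
On each cluster, let $\bar x$ be the value of $Yx$ at an active vertex, if there is one. This shows that
\[
\psi_{F,U}(x)\le\TV(x)+\sum_i\TV_{H_i}(x).
\]
By \eqref{eq:exp} and Markov's Inequality, for fixed $x$ the sum is at most $4K\TV(x)$ with probability at least $\frac12$.

\textbf{All vectors.} W.h.p.\ all $\Lambda$ runs succeed, and for every set $C$ of Theorem~\ref{thm:racke}, some run satisfies this bound for $x=\one_C$. The seminorm $\psi$ of the output is at most that of each run. So $\psi(\one_C)\le(4K+1)\delta(C)$ for all $C\in\mathcal R$. For arbitrary $x$, Theorem~\ref{thm:racke} and the triangle inequality give $\psi(x)\le O(K\log^3n)\TV(x)$. Note that $K$ does not depend on $\alpha$.
\end{proof}

\subsection{Trimming}
Lemma~\ref{lm:weak} does not control $x-\bar x$ with respect to the weights $\deg_F$ and $\mu\one_U$. We gain this control by giving up on a small region $Z$.

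\begin{lemma}\label{lm:trim}
Given an $\alpha$-approximator for $\tau\ne0$ and vertex weights $\nu$, we can compute in $\tO(\alpha^2)$ rounds a set $Z$ with $N_\tau(Z)\le3\nu(V)$ and the following property. Let $A=V\setminus Z$ and $\partial=\deg_{E(A,Z)}$. Every $z$ that vanishes on $Z$ satisfies
\[
\|z\|_{2\nu+\partial}\le3\TV_{E[A]}(z)+3\|z\|_\tau .
\]
\end{lemma}
\begin{proof}
We run $J=O(\log n)$ iterations with $\eps=1/(4J)$. We maintain $Z$, a flow $f$ in $G_\tau$, and a \emph{debt} $r\ge0$ supported on $A$. Initially $Z=\emptyset$, $f=0$, and $r=\nu$. Let $f_A(v)$ be the net flow from $v$ to $A\cup\{o\}$. After $j$ iterations, the invariant is
\begin{equation}\label{eq:inv}
|f|\le(1+j\eps)w,\qquad f_A(v)+r_v\ge\nu_v+(1-j\eps)\partial_v\quad\text{for all }v\in A .
\end{equation}
In an iteration, let $c=(w-f)^+\le3w$ on the arcs inside $A\cup\{o\}$, and $c=0$ elsewhere. Apply Lemma~\ref{lm:roc} with $s=r/2$. We may assume $X\subseteq A$, since the vertices of $Z$ affect neither $c(X)$ nor $s(X)$.

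\emph{If $r(X)\ge r(V)/2$, we change only the cut.} Move $X$ to $Z$ and cancel its debt. For every remaining $v\in A$, add $\sum_{u\in X}c(u,v)$ to $r_v$. Then $f_A(v)+r_v$ grows by $\sum_{u\in X}(f(u,v)+c(u,v))\ge\sum_{u\in X}w(uv)$, so \eqref{eq:inv} is preserved. The total debt falls by at least $r(X)-c(X)\ge r(V)/4$.

\emph{Otherwise, we change only the flow.} Add $g+g'$ to $f$, and subtract $\bar s$ from $r$. As $f+g\le\max\{f,w\}$ on every arc, the first part of \eqref{eq:inv} is preserved. The flow $g$ avoids $Z$, so $f_A(v)$ grows by at least $\bar s_v-\eps\partial_v$. This preserves the second part. The total debt falls by at least $r(V\setminus X)/2\ge r(V)/4$.

\textbf{The inequality.} For large enough $J$, the final debt is at most $\frac14\min\{1,\tau(V)\}$. Since $\|z\|_\infty\le\TV(z)+\|z\|_\tau/\tau(V)$, we get
\[
\|z\|_r\le\tfrac14N_\tau(z)=\tfrac14\big(\TV_{E[A]}(z)+\|z\|_\partial+\|z\|_\tau\big).
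\]
Multiplying \eqref{eq:inv} by $|z_v|$ and summing over $A$ gives
\[
\|z\|_\nu+\tfrac34\|z\|_\partial\le\tfrac54\big(\TV_{E[A]}(z)+\|z\|_\tau\big)+\|z\|_r .
\]
Together these imply the claim.

\textbf{The size of $Z$.} Consider an arc of $G_\tau$ that leaves the final set $Z$. When its tail was moved to $Z$, the arc left the set $X$ of that iteration and carried flow at least $w-c$. Afterwards only the flows $g'$ changed it, by at most $w/4$ in total. Hence $\frac34N_\tau(Z)\le(\dv f)(Z)+\sum c(X)$, where the sum is over the iterations that changed the cut. Every iteration contributes at most half of its total debt to the right-hand side, through $\bar s$ or through $c(X)$. These total debts sum to at most $4\nu(V)$. So $N_\tau(Z)\le\frac83\nu(V)$.
\end{proof}

\subsection{The Hierarchy}
We now combine the last two lemmas into one level of the construction. Let $\gamma:=2\gamma_0+3$.

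\begin{lemma}\label{lm:level}
Given an $\alpha$-approximator for an integer vector $\mu\ne0$, we can compute w.h.p.\ in $\tO(\alpha^2)$ rounds a set $A$ and a partition of $A$ into clusters with the following properties. Let $F'$ be the set of edges that leave a cluster, and let $\mu'=\deg_{F'}+\mu\one_{V\setminus A}$.
\begin{enumerate}
\item For every $x$ there is $\bar x$, constant on each cluster, with $\|(x-\bar x)\one_A\|_{\mu+\deg_{F'}}\le\gamma\TV(x)$.
\item For every $x$ we have $\|x\|_{\mu'}\le\|x\|_\mu+7\TV(x)$.
\item $\mu'(V)\le\mu(V)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compute $F$ and $U$ by Lemma~\ref{lm:weak}. Apply Lemma~\ref{lm:trim} with $\nu=2(\deg_F+\mu\one_U)$ and $\tau=\mu/8$, for which the given family is an $8\alpha$-approximator. The clusters are the components of $G[A]\setminus F$. So $\deg_{F'}\le\deg_F+\partial$ on $A$, and $\deg_{F'}=\partial$ on $Z$. Since $\TV_F(z)\le\|z\|_{\deg_F}$, Lemma~\ref{lm:trim} shows that every $z$ vanishing on $Z$ satisfies
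\begin{equation}\label{eq:link}
\|z\|_{\deg_F+\partial}+\|z\one_U\|_\mu\le3\TV_{E[A]\setminus F}(z)+\tfrac12\|z\one_{V\setminus U}\|_\mu .
\end{equation}

For (1), let $\bar x$ attain $\psi_{F,U}(x)$, and put $z=(x-\bar x)\one_A$. Then $\TV_{E[A]\setminus F}(z)\le\TV(x)$ and $\|z\one_{V\setminus U}\|_\mu\le\gamma_0\TV(x)$. Adding $\|z\one_{V\setminus U}\|_\mu$ to both sides of \eqref{eq:link} gives the claim.

For (2), comparing the two endpoints of each edge of $E(A,Z)$ shows that $\|x\one_Z\|_\partial\le\|x\one_A\|_\partial+\TV(x)$. With \eqref{eq:link} for $z=x\one_A$, we obtain
\[
\|x\|_{\deg_{F'}}\le2\|x\one_A\|_{\deg_F+\partial}+\TV(x)\le7\TV(x)+\|x\one_A\|_\mu .
\]
Now add $\|x\one_Z\|_\mu$ to both sides.

For (3), we have $\mu'(V)\le2w(F)+8N_\tau(Z)\le2w(F)+24\nu(V)\le98(w(F)+\mu(U))\le\mu(V)/2$.
\end{proof}

At level $0$, let $A_0=V$ with singleton clusters, $F_0=E$, and $\mu_0=\deg_E$. Level $i$ consists of the set $A_i$, its clusters, the edge set $F_i$ and the weights $\mu_i$ that Lemma~\ref{lm:level} produces from $\mu_{i-1}$. These weights are integers, so $\mu_L=0$ for some $L=O(\log n)$. Let $\C_t$ be the family whose $i$-th layer, for $0\le i\le t$, consists of the components of $G\setminus(F_i\cup\dots\cup F_t)$.

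\begin{lemma}\label{lm:stack}
If levels $0,\dots,t$ have been computed, then $\C_t$ is an $O(\gamma\log^4n)$-approximator for $\mu_t$.
\end{lemma}
\begin{proof}
Fix $x$. Let $x^0=x$, and for $1\le j\le t$ let $x^j$ be the vector $\bar x$ of property (1) at level $j$. Put $z^j=(x-x^j)\one_{A_j}$. Then $\TV(z^j)\le\TV(x)+\|z^j\|_{\deg_{F_j}}\le(1+\gamma)\TV(x)$, and $\|z^j\|_{\mu_j}=\|z^j\|_{\deg_{F_j}}\le\gamma\TV(x)$. Repeated use of property (2) gives
\begin{equation}\label{eq:up}
\|z^j\|_{\mu_k}\le O(\gamma\log n)\TV(x)\qquad\text{for }j\le k\le t .
\end{equation}

Set $A_{t+1}=V$, $x^{t+1}=0$, and $z^{t+1}=x$. For $0\le i\le t+1$, define $\hat x^i_v:=x^j_v$, where $j$ is the least index $j\ge i$ with $v\in A_j$. We claim that
\begin{equation}\label{eq:claim}
\|x-\hat x^i\|_{\mu_k}\le O(\gamma\log^2n)\TV(x)+\|x\|_{\mu_t}\qquad\text{for }\max\{0,i-1\}\le k\le t .
\end{equation}
To see this, group the vertices by their index $j$. On group $j$ we have $x-\hat x^i=z^j$. If $j\le k$, we use \eqref{eq:up}. If $j>k$, the group avoids $A_{k+1},\dots,A_{j-1}$, so $\mu_k\le\mu_{j-1}$ on it. It then contributes at most $\|z^j\|_{\mu_{j-1}}$. This is at most $\gamma\TV(x)$ for $j\le t$ by property (1), and it equals $\|x\|_{\mu_t}$ for $j=t+1$.

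Now write $x=\sum_{i=0}^t(\hat x^i-\hat x^{i+1})$. For every $j\ge i$, a set $C$ of layer $i$ lies inside one cluster of level $j$ or outside $A_j$. So the $i$-th term takes a constant value $a_C$ on $C$. Moreover, $N_{\mu_t}(C)\le\mu_t(C)+\sum_{k=i}^t\deg_{F_k}(C)\le2\sum_{k=i}^t\mu_k(C)$. By \eqref{eq:claim},
\[
\sum_{C\in\C_t}|a_C|N_{\mu_t}(C)\le2\sum_{0\le i\le k\le t}\|\hat x^i-\hat x^{i+1}\|_{\mu_k}\le O(\gamma\log^4n)\,N_{\mu_t}(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:flow}]
For $t=0,1,\dots$, Lemma~\ref{lm:stack} provides the approximator that Lemma~\ref{lm:level} needs to compute level $t+1$. Its quality $\alpha=O(\gamma\log^4n)$ is the same at all levels, so the total time is $\tO(1)$ rounds. The final family $\C_L$ is an $\alpha$-approximator for $\mu=0$. Its layers are nested, and its top layer is $\{V\}$ because $F_L=\emptyset$. Lemma~\ref{lm:route} now gives Theorem~\ref{thm:flow}.
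\end{proof}

\section{Approximating the Sparsest Cut}\label{sec:cuts}

\subsection{Upper Bound for Approximating the Sparsest Cut}
We play the game of \cite{OSVV08}, with rounded flows in place of path decompositions. Here it suffices to analyze one fixed cut.

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $\Deg=\diag(\deg_E)$ and $\mathcal L_H=\Deg^{-1/2}L_H\Deg^{-1/2}$. We construct graphs $H_1,\dots,H_K$ with $\deg_{H_i}\le\deg_E$, where $K=O(\log^2n)$. Each $\mathcal L_{H_i}$ has its spectrum in $[0,2]$ and annihilates $\sqrt{\deg_E}$.

\textbf{Step $i$.} Let $\mathcal A=\frac12\sum_{j<i}\mathcal L_{H_j}$, and let $y_v$ be the rows of $Y=\Deg^{-1/2}e^{-\mathcal A/2}$. Compute $p=Y\sigma$ for a uniform sign vector $\sigma$, using $\tO(1)$ terms of the Taylor series. Order the vertices by $p$, breaking ties by identifier, and find a degree-weighted median $v^*$ by binary search. Set $b_v=\deg_E(v)$ above $v^*$ and $b_v=-\deg_E(v)$ below it. Choose $b_{v^*}$ so that $b(V)=0$. Then $|b|\le\deg_E$.

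Theorem~\ref{thm:flow} gives a cut $S_i$ and a flow $f$ that routes $b$ with congestion $c_i\le2|b(S_i)|/\delta(S_i)\le2/\phi(S_i)$. Apply Theorem~\ref{thm:forest} to $f/2$ with $\zeta=\frac14$, and then Lemma~\ref{lm:transport}. Let $H=H_i$ have weight matrix $\Pi+\Pi^T$. If the rounding error exceeds $\zeta$, let $H$ be empty.

\textbf{Progress.} Let $\Phi=\tr e^{-\mathcal A}-1$. W.h.p., $\deg_H(v)\ge\deg_E(v)/4$ for all $v\ne v^*$, and $p_{v^*}$ lies between the values of $p$ at the two ends of each edge of $H$. Together with Hoeffding's Inequality, this gives w.h.p.
\begin{align*}
\tr(e^{-\mathcal A}\mathcal L_H)&=\sum_{uv}H_{uv}\|y_u-y_v\|_2^2\ge\frac1\Lambda\sum_{uv}H_{uv}(p_u-p_v)^2\\
&\ge\frac1{4\Lambda}\sum_v\deg_E(v)(p_v-p_{v^*})^2\ge\frac1{4\Lambda}\|e^{-\mathcal A/2}\sigma^\perp\|_2^2,
\end{align*}
where $\sigma^\perp$ is the part of $\sigma$ orthogonal to $\sqrt{\deg_E}$. The last squared norm has mean $\Phi$ and never exceeds $n\Phi$. Hence $\E\tr(e^{-\mathcal A}\mathcal L_H)\ge\Phi/(8\Lambda)$. By the Golden--Thompson Inequality, and since $e^{-a}\le1-a/2$ on $[0,1]$, the step decreases $\Phi$ by at least $\frac14\tr(e^{-\mathcal A}\mathcal L_H)$. So after $K=O(\Lambda\log n)$ steps, $\Phi\le1/n$ with probability at least $0.9$. In that case the second-smallest eigenvalue of the final matrix $\mathcal A$ is at least $\ln n$.

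\textbf{Approximation ratio.} Let $S^*$ be the smaller side of a sparsest cut. Applying the eigenvalue bound to $\Deg^{1/2}\one_{S^*}$ gives $\sum_i\TV_{H_i}(\one_{S^*})\ge\Vol(S^*)\ln n$. On the other hand, $\E[\TV_{H_i}(\one_{S^*})/c_i]\le\delta(S^*)/2$. So with probability at least $\frac12$, we have $\sum_i\TV_{H_i}(\one_{S^*})/c_i\le K\delta(S^*)$. If both bounds hold, then $c_i\ge\ln n/(K\phi(G))$ for some $i$, and thus $\phi(S_i)\le O(\log n)\phi(G)$. We repeat the game $O(\log n)$ times and output the best cut found.
\end{proof}

\subsection{Upper Bound for Approximating the $k$-Way Sparsest Cut}
We solve the problem on the tree of the hierarchy by a standard greedy algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:kway}]
View $\C_L$ as a tree with one node for each set of each layer, with leaves $V$, and with weight $\delta(C)$ on the edge above $C$. For a set $X$ of nodes, let $S(X)$ be its leaves, and let $\operatorname{cut}(X)$ be the weight of the tree edges leaving it.

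Up to a constant vector, $\one_{S(X)}$ is a signed sum of the vectors $\one_C$ over these tree edges. So $\delta(S(X))\le\operatorname{cut}(X)$. Conversely, write $\one_S=\sum a_C\one_C$ as in Definition~\ref{def:apx}, and give each node the sum of the coefficients on its path to the root. A uniform threshold in $(0,1)$ cuts the edge above $C$ with probability at most $|a_C|$. So some $X$ has $S(X)=S$ and $\operatorname{cut}(X)\le\alpha\delta(S)$.

Fix $\theta>0$. The \emph{value} of $X$ is $\operatorname{cut}(X)-\theta\Vol(S(X))$. We process the layers from the bottom up. For a leaf, let $h(v)=-\theta\deg_E(v)$. Call $C$ \emph{closed} if $h(C)+\delta(C)<0$. For an inner node, let $h(C)$ be the sum over its children $C'$ of $\delta(C')$ if $C'$ is closed, and of $\min\{h(C'),\delta(C')\}$ otherwise. Starting at a closed node $C$, repeatedly add all non-closed children with $h(C')<\delta(C')$. This yields a set of value $h(C)+\delta(C)<0$, and these sets are disjoint for different $C$. So $k$ closed nodes give $k$ disjoint non-empty vertex sets with $\delta(V_i)<\theta\Vol(V_i)$.

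Next, every connected set $X$ of negative value contains a closed node. Otherwise, induction from the leaves shows that the part of $X$ in the subtree of any $C\in X$ has value at least $h(C)$, not counting the edge above $C$. For the top node $C$, the value of $X$ is then at least $h(C)+\delta(C)\ge0$.

Finally, let $V_1,\dots,V_k$ attain $\phi_k$. Let $X_i$ be a smallest set that minimizes $\operatorname{cut}(X_i)$ subject to $S(X_i)=V_i$. These sets are disjoint, because $\operatorname{cut}(X_i\setminus X_j)+\operatorname{cut}(X_j\setminus X_i)\le\operatorname{cut}(X_i)+\operatorname{cut}(X_j)$. If $\theta>\alpha\phi_k$, each $X_i$ has negative value, and so does one of its components. Hence there are at least $k$ closed nodes. Trying $O(\log n)$ powers of two for $\theta$ gives the ratio $2\alpha$.
\end{proof}

\subsection{Upper Bound for Expander Decomposition}
The recursion follows \cite{SW19}.

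\begin{proof}[Proof of Theorem~\ref{thm:ed}]
We may assume that $\phi\ge1/\Vol(V)$ and that $\phi$ is a power of two. Let $\tau=4\phi\deg_E$. We treat all unfinished connected parts $C$ in parallel, starting with $V$. Below, cuts are measured in $G[C]$ and volumes in $G$.

Compute the hierarchy of $G[C]$. The \emph{small side} of one of its sets $K$ is $K$ if $\tau(K)\le\tau(C)/2$, and $C\setminus K$ otherwise. The small sides form a laminar family. Call a small side $S$ \emph{sparse} if $\delta(S)<12\alpha\tau(S)$, and let $U$ be the union of the sparse ones. If $\tau(U)\ge\tau(C)/12$, we cut out the maximal sparse sides. This removes weight at most $12\alpha\tau(C)$, and every resulting component has volume at most $\frac{11}{12}\Vol(C)$.

Otherwise, we apply Lemma~\ref{lm:trim} to $G[C]$ with $\nu=2\tau\one_U$. To get an approximator for $\tau$, compute the hierarchy of $G[C]_\tau$, with a virtual ground vertex and weights scaled to integers. Then complement the sets that contain $o$, and split all sets into components. We obtain $N_\tau(Z)\le6\tau(U)\le\tau(C)/2$. The set $A=C\setminus Z$ is finished, and the components of $Z$ are unfinished. In total there are $O(\log n)$ stages, each removing weight $O(\alpha\phi)w(E)$.

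It remains to show that $A$ expands. The seminorm $\psi(x)=\min_{a\in\R}\|(x-a\one)\one_{C\setminus U}\|_\tau$ satisfies $\psi(\one_K)\le\delta(K)/(12\alpha)$ for every set $K$ of the hierarchy of $G[C]$. Hence $\psi(\one_S)\le\delta(S)/12$ for all $S$. Let $S\subseteq A$ with $\tau(S)\le\tau(A)/2$. As $\tau(U)<\tau(C)/12$, we have $\psi(\one_S)\ge\tau(S\setminus U)/2$. This and Lemma~\ref{lm:trim} for $z=\one_S$ give
\begin{align*}
6\tau(S\setminus U)&\le w(E(S,A\setminus S))+\partial(S),\\
4\tau(S\cap U)+\partial(S)&\le3w(E(S,A\setminus S))+3\tau(S).
\end{align*}
Adding them yields $w(E(S,A\setminus S))\ge\tau(S)/4=\phi\Vol(S)$.
\end{proof}

\subsection{Lower Bounds}\label{sec:lb}
Letting all vertices decide whether a marked subgraph is spanning and connected takes $\tilde\Omega(\SQ(G))$ CONGEST rounds on every topology $G$, even a known one \cite{HWZ21}. The standard reductions \cite{DHK12,DMP15} transfer this bound to our problems, when all vertices must learn the approximate value. Give the marked edges a large polynomial weight $\omega$, and the other edges weight $1$.

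Let $b=\one-n\one_r$ for a fixed vertex $r$. Then $\opt(b)\le n/\omega$ if the answer is yes, and $\opt(b)\ge1/n^2$ otherwise. So any polynomial approximation of $\opt(b)$ needs $\tilde\Omega(\SQ(G))$ rounds.

For the sparsest cut, first check in $O(D)$ rounds that every vertex has a marked edge. Then $\phi(G)\ge1/n^2$ if the answer is yes, and $\phi(G)\le n^2/\omega$ otherwise. So the same bound holds, up to an additive $O(D)$.

\begin{thebibliography}{99}\small
\bibitem{ADPW25} Y. Abd-Elhaleem, M. Dory, M. Parter, O. Weimann. Distributed maximum flow in planar graphs. PODC 2025.
\bibitem{AKL24} A. Agarwal, S. Khanna, H. Li, P. Patil, C. Wang, N. White, P. Zhong. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. SODA 2024.
\bibitem{CMPS25} D. Chen, S. Meierhans, M. Probst Gutenberg, T. Saranurak. Parallel and distributed expander decomposition: simple, fast, and near-optimal. SODA 2025.
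\bibitem{DHK12} A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg, R. Wattenhofer. Distributed verification and hardness of distributed approximation. SIAM J. Comput., 2012.
\bibitem{DMP15} A. Das Sarma, A. R. Molla, G. Pandurangan. Distributed computation of sparse cuts via random walks. ICDCN 2015.
\bibitem{FLL25} H. Fleischmann, G. Z. Li, J. Li. Faster weak expander decompositions and approximate max flow. arXiv:2511.02943.
\bibitem{FGL21} S. Forster, G. Goranci, Y. P. Liu, R. Peng, X. Sun, M. Ye. Minor sparsifiers and the distributed Laplacian paradigm. FOCS 2021.
\bibitem{GH16} M. Ghaffari, B. Haeupler. Distributed algorithms for planar networks II: low-congestion shortcuts, MST, and min-cut. SODA 2016.
\bibitem{GKK15} M. Ghaffari, A. Karrenbauer, F. Kuhn, C. Lenzen, B. Patt-Shamir. Near-optimal distributed maximum flow. PODC 2015.
\bibitem{GZ22} M. Ghaffari, G. Zuzic. Universally-optimal distributed exact min-cut. PODC 2022.
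\bibitem{HWZ21} B. Haeupler, D. Wajc, G. Zuzic. Universally-optimal distributed algorithms for known topologies. STOC 2021.
\bibitem{JSS24} A. Jambulapati, S. Sachdeva, A. Sidford, K. Tian, Y. Zhao. Eulerian graph sparsification by effective resistance decomposition. arXiv:2408.10172.
\bibitem{KRV09} R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM, 2009.
\bibitem{KM15} F. Kuhn, A. R. Molla. Distributed sparse cut approximation. OPODIS 2015.
\bibitem{LL25} J. Li, O. Li. A simple and fast algorithm for fair cuts. IPCO 2025.
\bibitem{LNPS23} J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA 2023.
\bibitem{LRW25} J. Li, S. Rao, D. Wang. Congestion-approximators from the bottom up. SODA 2025.
\bibitem{MdV25} Y. Maus \textcircled{r} T. de Vos. Distributed sparsest cut via eigenvalue estimation. arXiv, August 2025.
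\bibitem{OSVV08} L. Orecchia, L. Schulman, U. Vazirani, N. Vishnoi. On partitioning graphs via single commodity flows. STOC 2008.
\bibitem{Rac02} H. R\"acke. Minimizing congestion in general networks. FOCS 2002.
\bibitem{RGH22} V. Rozho\v n, C. Grunau, B. Haeupler, G. Zuzic, J. Li. Undirected $(1+\eps)$-shortest paths via minor-aggregates. STOC 2022.
\bibitem{SW19} T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\bibitem{Sen26} S. Senge. Exact shortest paths and maximum flow in planar networks in the CONGEST model. arXiv:2611.02256.
\bibitem{She13} J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
\bibitem{Vau26} T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.
\bibitem{VWB26} T. de Vos, L. Wennmann, M. Baumecker, Y. Maus, F. Schager. Distributed Santa Claus via global rounding. arXiv:2604.27983.
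\bibitem{ZGY22} G. Zuzic, G. Goranci, M. Ye, B. Haeupler, X. Sun. Universally-optimal distributed shortest paths and transshipment via graph-based $\ell_1$-oblivious routing. SODA 2022.
\end{thebibliography}

\appendix
\section{The Multiplicative Weights Method}\label{app}

\subsection{Routing (Proofs of Lemmas~\ref{lm:route} and~\ref{lm:roc})}\label{app:mwu}
We write $N=N_\mu$ and extend every vector by $x_o=0$.

\paragraph{The Game.}
The experts are the vectors $e=\pm\one_C/N(C)$ for $C\in\C$ with $N(C)>0$. In step $i$, expert $e$ has weight $\exp(\eta\langle e,\rho_1+\dots+\rho_{i-1}\rangle)$, where $\eta=\eps/(150\alpha)$. Let $x^i$ be the weighted average of the experts. Computing it takes $O(1)$ aggregations per layer. Suppose that we always answer with a vector $\rho_i$ such that
\begin{equation}\label{eq:answer}
\langle x^i,\rho_i\rangle\le0,\qquad|\rho_i(C)|\le6N(C)\quad\text{for all }C\in\C .
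\end{equation}
Since $e^a\le1+a+a^2$ for $|a|\le1$, the total weight grows by a factor of at most $1+36\eta^2$ per step. After $K=O(\alpha^2\eps^{-2}\log n)$ steps, the average $\bar\rho$ of the answers therefore satisfies
\[
\langle e,\bar\rho\rangle\le36\eta+\frac{\ln(2|\C|)}{\eta K}\le\frac\eps{2\alpha}
\]
for every expert. Hence $\opt_\mu(\bar\rho)\le\eps/2$.

\paragraph{Level Sets.}
Given vectors $x,s$ and arc capacities $c$, let $X_\theta=\{v\in V:x_v>\theta\}$. For $\theta\ge0$ and $x'=\min\{x^+,\theta\}$, we have
\[
\Psi(\theta):=\int_0^\theta\big(s(X_a)-c(X_a)\big)\,da=\langle s,x'\rangle-\sum_{(u,v)}c(u,v)(x'_u-x'_v)^+ ,
\]
which takes $O(1)$ aggregations to evaluate. The entries of $x$ are fixed-point numbers with $\tO(1)$ bits. If $\Psi(\infty)>0$, binary search finds consecutive such numbers $\theta<\theta'$ with $\Psi(\theta)\le0<\Psi(\theta')$. Then $s(X_\theta)>c(X_\theta)$.

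Let $g^x$ be the flow that sends $c(u,v)$ along every arc with $x_u>x_v$, and nothing along edges with $x_u=x_v$. It satisfies $g^x\le c$ and
\begin{equation}\label{eq:best}
\langle x,\dv g^x\rangle=\sum_{(u,v)}c(u,v)(x_u-x_v)^+\ge\int_0^\infty c(X_a)\,da .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lm:route}]
We \emph{test} a value $\lambda>0$ as follows. If some $C\in\C$ has $|b(C)|>\lambda N(C)$, the test fails with this set. Otherwise, play the game with $c=\lambda w$ and $\rho_i=(b-\dv g^{x^i})/\lambda$. Condition \eqref{eq:answer} holds unless $\langle x^i,b\rangle>\lambda N(x^i)$. In that case, since $N(x)=N(x^+)+N(x^-)$, we have $\Psi(\infty)>0$ for $(x^i,b)$ or for $(-x^i,-b)$. The test then fails with a set $S$ that has $|b(S)|>\lambda N(S)$. If the test passes, the average flow has congestion at most $\lambda$ and leaves a demand $b'$ with $\opt_\mu(b')\le\eps\lambda/2$.

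Let $\lambda_0$ be $\max_{C\in\C}|b(C)|/N(C)$, rounded down to a power of two. Every test with $\lambda\ge2\alpha\lambda_0$ passes. Binary search over the values $\lambda_0+j\eps\lambda_0$ finds a passing $\lambda$, together with a set $S$ that has $|b(S)|\ge(1-\eps)\lambda N(S)$.

We route $b'$ by $O(\log n)$ further tests with accuracy $1$ and values $\eps\lambda/2,\eps\lambda/4,\dots$. All of them pass. The last remaining demand is polynomially smaller, and we route it on a spanning tree. The total congestion is at most $(1+2\eps)\lambda$. Rescaling $\eps$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:roc}]
We maintain current supplies $s'$, initially $s$. A set $S$ with $c(S)<s'(S)$ may be \emph{discarded}, which sets $s'$ to zero on $S$. Let $X$ be the union of all discarded sets. Then $c(X)\le\sum_Sc(S)\le s(X)$, and $s\one_{V\setminus X}\le s'\le s$ at all times.

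First go through the layers of $\C$ and discard every set that qualifies. From then on, $s'(C)\le c(C)\le3N(C)$ for all $C\in\C$. Now play the game. In step $i$, if $\Psi(\infty)>0$ for $(x^i,s')$, discard the level set $X_\theta$ found by the binary search. Since $\Psi(\theta)\le0$, in either case we now have
\[
\langle x^i,s'\rangle\le\int_0^\infty s'(X_a)\,da\le\int_0^\infty c(X_a)\,da .
\]
By \eqref{eq:best}, the answer $\rho_i=s'-\dv g^{x^i}$ satisfies \eqref{eq:answer}. Let $\bar s$ and $g$ be the averages of the supplies and of the flows over all steps. Then $\opt_\mu(\bar s-\dv g)\le\eps/2$, and Lemma~\ref{lm:route} with accuracy $1$ gives $g'$.
\end{proof}

\subsection{Bit Precision}
All numbers are dyadic rationals with $\tO(1)$ bits. We round $\xi$ and $\eps$ down, and the length of the game up, to powers of two. Flows, supplies, capacities and debts are then changed only by sums, comparisons, and multiplications with numbers of $\tO(1)$ bits. So they are stored exactly. The following quantities are computed with additive error $2^{-\log^2n}$.

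\paragraph{The Vectors $x^i$.}
We answer the rounded vector. For the true vector, the first inequality of \eqref{eq:answer} then holds up to $n^{-\omega(1)}$, which the slack in $\eta$ absorbs. Here we may assume $\eps\ge1/n$, since otherwise there is time to collect the whole graph.

\paragraph{Matrix--Vector Products.}
The matrices $W$, $Y$, $\Pi$, $\mathcal P$ and $\mathcal A$ are defined exactly from stored data, and only their products with vectors are approximated. Each product consists of $\tO(1)$ linear steps of norm $n^{O(1)}$, so $\tO(1)$ bits suffice. The products are used in three places. Lemma~\ref{lm:labels} has a factor $2$ to spare. In Lemma~\ref{lm:circ}, we round the values on $R$, complete them exactly on $T$, and multiply by one uniform sign, so that $z$ is exactly a symmetric circulation. In the proof of Theorem~\ref{thm:cut}, the error changes the expected decrease of $\Phi$ by only $n^{-\omega(1)}$.

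\end{document}
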